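\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[top=1.2in,bottom=1.4in,left=1.3in,right=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Kb}{\overline{K}}

\title{Strongly dense subgroups exist over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a semisimple group over a field $K$ has a strongly dense free subgroup of $K$-points, unless $K$ is algebraic over a finite field. This settles the case of transcendence degree one in positive characteristic, which was left open by Breuillard, Guralnick and Larsen. After adjoining one variable to $K$, the free group can be replaced by any closed orientable surface group of genus at least two. The proof uses a theorem of Liebeck and Seitz to confine the failure of Zariski density to a single proper subvariety of the space of triples of flags.
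\end{abstract}

\maketitle
\sloppy

\section{Introduction}

Let $G$ be a nontrivial connected semisimple group over a field $K$. A nonabelian subgroup of $G(K)$ is called \emph{strongly dense} if any two of its elements either commute or generate a Zariski-dense subgroup of $G$. The notion is due to Breuillard, Green, Guralnick and Tao \cite{BGGT}, who produced free groups of this kind over large fields and later applied them to expansion in finite simple groups. Breuillard, Guralnick and Larsen \cite{BGL} reduced the size of the field: it suffices that $K$ have transcendence degree at least one in characteristic zero, or at least two in positive characteristic. In this note we determine exactly which fields will do.

There is one evident obstruction. If $K$ is algebraic over a finite field, then every finitely generated subgroup of $G(K)$ is finite. Our main result says that there is no other.

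\begin{theorem}\label{thm:free}
Let $K$ be a field which is not algebraic over a finite field, and let $G$ be a nontrivial connected semisimple $K$-group. Then $G(K)$ contains a strongly dense free subgroup of rank two.
\end{theorem}

The case that motivates this note is $K=\F_p(t)$, together with its algebraic extensions. The proof is the same for all fields, and makes no assumption on the characteristic or on the $K$-form of $G$. It also yields strongly dense free subgroups of $\SL_n(\F_p[t])$.

Strongly dense surface groups were found in $\SL_3(\R)$ by Long and Reid, and in $\SL_n(\R)$ by Long, Reid and Wolff \cite{LRW}; see also \cite{BGL}. We obtain them at the cost of a single variable. Write $\Sigma_g$ for the closed orientable surface of genus $g$.

\begin{theorem}\label{thm:surface}
Let $K$ and $G$ be as in Theorem~\ref{thm:free}, let $x$ be an indeterminate, and let $g\geqslant 2$. Then $G(K(x))$ contains a strongly dense subgroup isomorphic to $\pi_1(\Sigma_g)$.
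\end{theorem}

For split $G$ this gives surface groups in $G(\F_p(t,x))$ and in $G(\Q(x))$. Transcendence degree two over $\F_p$ is also the degree in which Fisher, Larsen, Spatzier and Stover \cite{FLSS} constructed faithful representations of surface groups into $\PGL_2$. We do not answer their question about degree one. Nor do we decide whether every Zariski-dense subgroup of $G(K)$ contains a strongly dense one.

Our argument has some resemblance to the method of \cite{LRW}. There, the failure of Zariski density is confined to proper subvarieties, a Zariski-dense set of representations is shown to escape them, and a free group supplies the witnesses for the surface group. There is one subvariety for each pair of words, and countably many subvarieties can exhaust the points over a countable field. We work instead in a space in which \emph{one} subvariety serves for all pairs of words.

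To state this we need some terminology. Let $\Omega\supset K$ be an algebraically closed field, and let $\Fl$ be the variety of Borel subgroups of $G$, or \emph{flags}. Suppose that $\Omega$ is given a non-archimedean absolute value. An element $h\in G(\Omega)$ is \emph{loxodromic} if it lies in a maximal torus $T$ and $|\alpha(h)|\neq 1$ for every root $\alpha$ of $T$. In that case $T=Z_G(h)^\circ$. The roots with $|\alpha(h)|>1$ define a flag $h^+$, and $h^-=(h^{-1})^+$ is opposite to it. For a simple root $\alpha$ of $h^+$, put $\ell_\alpha(h)=\log|\alpha(h)|$. We call $h$ \emph{separated} if
\[
\ell_\alpha(h)/\ell_\beta(h)\in(\tfrac12,1)\cup(1,2)
\]
whenever $\alpha$ and $\beta$ belong to different simple factors of $G$ over $\Omega$. This condition is empty if there is only one factor.

\begin{theorem}\label{thm:flags}
There is a proper Zariski-closed subset $Z\subset\Fl^3$, invariant under $G$ and under permutations, and defined over the algebraic closure $\Kb$ of $K$ in $\Omega$, such that the following holds for every non-archimedean absolute value on $\Omega$. Let $h_1,h_2,h_3$ be loxodromic, with $h_1$ separated. If none of the eight triples $(h_1^\pm,h_2^\pm,h_3^\pm)$ lies in $Z$, then $\langle h_1,h_2,h_3\rangle$ is Zariski-dense in $G$.
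\end{theorem}

For $\SL_3$, one piece of $Z$ consists of the triples of flags tangent to a conic, which are detected by the classical triple ratio. Separation is there to exclude diagonal subgroups, which in positive characteristic can be twisted by any power of Frobenius.

Theorem~\ref{thm:free} follows from Theorem~\ref{thm:flags} because a free group has only finitely many types of tripod in its Cayley tree. The estimates needed are those of the ping-pong of Tits \cite{Tits} and Benoist \cite{Benoist}, which we reprove in the ultrametric case. For Theorem~\ref{thm:surface} we bend a double of the free group by a transcendental parameter, a device due to Shalen \cite{Shalen}.

\section{Proofs}

Theorem~\ref{thm:flags} comes down to a count of dimensions:

\medskip
\noindent\emph{Asking a flag to be attached to a given maximal subgroup $M$ imposes more than $\frac13\dim G/M$ conditions. So three generic flags are not attached to a common conjugate of $M$.}
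\medskip

We use three published results about a simple group $G$ over an algebraically closed field of any characteristic.
\begin{itemize}
\item[(A)] $G$ has finitely many conjugacy classes of maximal closed subgroups of positive dimension \cite[Corollary 3]{LS}.
\item[(B)] If $M$ is such a subgroup, then $M$ is parabolic or $M^\circ$ is reductive. This is due to Borel and Tits; see \cite[\S30.4]{Humphreys}.
\item[(C)] If an element of the Weyl group has an eigenvalue of order $d$ in the reflection representation, then $d$ divides one of the degrees of the Weyl group \cite[Theorem 3.4]{Springer74}. In particular, $d$ is at most the Coxeter number.
\end{itemize}
Standard facts about algebraic groups can be found in \cite{Borel,SpringerLAG}. For a cocharacter $\lambda$ of $G$, we write $P_G(\lambda)$ for the associated parabolic subgroup. We call $\lambda$ \emph{$G$-regular} if $P_G(\lambda)$ is a Borel subgroup.

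\begin{lemma}\label{lem:count}
Let $G$ be simple and adjoint over $\Omega$, and put $N=\dim\Fl$. To each maximal closed subgroup $M$ of positive dimension one can attach a closed $M$-invariant subset $Y_M\subset\Fl$, canonically and without reference to an absolute value, such that:
\begin{enumerate}
\item[(a)] $Y_M$ is empty, or $\dim G/M+3\dim Y_M<3N$;
\item[(b)] if $h\in M^\circ$ is loxodromic, then $h^+\in Y_M$ or $h^-\in Y_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (B) there are two cases.

Suppose first that $M$ is parabolic, and put $d=\dim G/M>0$. Let $Y_M$ be the union of the $M$-orbits in $\Fl$ of dimension at most $N-d/2$. There are finitely many orbits, so $Y_M$ is closed. Since $d+3(N-d/2)<3N$, we have (a).

A loxodromic $h\in M$ lies in a maximal torus of $M$, which must be $T=Z_G(h)^\circ$. Let $n_+$ and $n_-$ be the numbers of roots of $T$ in $M$ with $|\alpha(h)|>1$ and $|\alpha(h)|<1$ respectively. Then $n_++n_-=2N-d$. The stabilizer of $h^\pm$ in $M$ contains $T$ and $n_\pm$ root subgroups, so $\dim (M\cdot h^\pm)\leqslant n_\mp$. One of $n_+$, $n_-$ is at most $N-d/2$, which proves (b).

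Suppose now that $R=M^\circ$ is reductive. Let $Y_M$ be the set of flags $P_G(\lambda)$, where $\lambda$ runs over the $G$-regular cocharacters of $R$. It is $M$-invariant.

To prove (b), let $h\in R$ be loxodromic, and let $S$ be a maximal torus of $R$ containing $h$. Then $S\subset Z_G(h)^\circ$. The map $\chi\mapsto\log|\chi(h)|$ is an element of $X_*(S)\otimes\R$ on which no root of $G$ vanishes. Choose $\lambda\in X_*(S)$ on which the roots of $G$ have the same signs. Then $h^+=P_G(\lambda)\in Y_M$.

It remains to show that $Y_M$ is closed and satisfies (a), and we may assume it is nonempty. Fix a maximal torus $S$ of $R$. It has a $G$-regular cocharacter, so $T=Z_G(S)$ is a maximal torus of $G$. Every element of $Y_M$ is $R$-conjugate to one of the finitely many Borel subgroups containing $T$. Moreover $P_G(\lambda)\cap R$ contains the parabolic subgroup $P_R(\lambda)$ of $R$. Hence $Y_M$ is a finite union of closed $R$-orbits, each of dimension at most the number $N_R$ of positive roots of $R$.

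Put $r=\dim T$ and $s=\dim S\geqslant1$. As $\dim G=2N+r$ and $\dim M=2N_R+s$, statement (a) follows from
\begin{equation}\label{eq:count}
N_R-s<N-r.
\end{equation}
If $s=r$, this holds because $R\neq G$. So let $s<r$. Then $r\geqslant2$, the Coxeter number $c$ of $G$ is at least $3$, and $N=rc/2$.

Consider an irreducible component of the root system of $R$, of rank $s_j$ and Coxeter number $c_j$. Its Coxeter element has an eigenvalue of order $c_j$ on $X_*(S)\otimes\C$, and is represented by an element of $N_R(S)$. This element normalizes $T=Z_G(S)$, so it defines an element of the Weyl group of $G$ with the same eigenvalue. By (C), $c_j\leqslant c$. Therefore $N_R=\sum_j s_jc_j/2\leqslant sc/2$, and
\[
N_R-s\leqslant s\,(c/2-1)<r\,(c/2-1)=N-r. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flags}]
Passing to the adjoint group changes neither the flags, the roots, nor Zariski density. So we may assume that $G=G_1\times\dots\times G_k$ over $\Omega$, with each $G_i$ simple and adjoint.

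Suppose first that $k=1$. Let $Z$ be the Zariski closure of the union of the sets $Y_M^3$, over all $M$ as in Lemma~\ref{lem:count}. By (a), the conjugates of a given $M$ contribute a set of dimension less than $3N$. By (A), it follows that $Z$ is proper. It is invariant under $G$ and under permutations. Being canonical, it is also invariant under $\mathrm{Aut}(\Omega/\Kb)$, and so it is defined over $\Kb$.

Let $L$ be the Zariski closure of $\langle h_1,h_2,h_3\rangle$. It has positive dimension, since $h_1$ has infinite order. Assume that $L\neq G$, and choose a proper closed subgroup $L'\supset L$ of largest dimension. The normalizer $M$ of $(L')^\circ$ is then a maximal closed subgroup containing $L$. Each $h_j$ has a positive power in $M^\circ$, and this power has the same two flags. By (b), one of the eight triples lies in $Y_M^3\subset Z$, contrary to hypothesis.

For general $k$, let $Z$ be the union of the preimages of the sets just constructed for the factors. Let $L$ now be the identity component of the Zariski closure of $\langle h_1,h_2,h_3\rangle$. By the simple case, $L$ maps onto every $G_i$. Its radical therefore maps trivially to every $G_i$, so $L$ is semisimple. Each $G_i$ is the image of exactly one simple factor of $L$, and the other factors map trivially to it. If distinct $G_i$ come from distinct factors, then $\dim L\geqslant\dim G$ and we are done.

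Otherwise one simple factor $L_0$ maps by isogenies $\pi$ and $\pi'$ onto two factors $G_i$ and $G_{i'}$. Let $h\in L$ be a positive power of $h_1$. It lies in a maximal torus of $L$, so its components in $G_i$ and $G_{i'}$ are $\pi(h_0)$ and $\pi'(h_0)$ for some $h_0$ in a maximal torus of $L_0$.

An isogeny induces a bijection of roots, under which each root of the target pulls back to $q$ times a root of the source \cite[9.6.3]{SpringerLAG}. Here $q$ may depend on the root, and is a power of the characteristic exponent. Thus $h_0$ is loxodromic, and the positive systems defined by $h_0$, $\pi(h_0)$ and $\pi'(h_0)$ correspond. So do their simple roots, which span the extremal rays of the positive cones. A simple root of $L_0$ therefore gives simple roots $\alpha$ of $G_i$ and $\beta$ of $G_{i'}$ with $\ell_\alpha(h)/\ell_\beta(h)=q/q'$. This ratio equals $1$ or lies outside $(\frac12,2)$, which contradicts the separation of $h_1$.
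\end{proof}

From now on $\Omega$ contains $K(x)$, and $G_1,\dots,G_k$ are the simple factors of $G$ over $\Omega$. We enlarge $Z$ by the triples in which some two flags are not opposite. It keeps all the properties in Theorem~\ref{thm:flags}.

For each simple root $\alpha$, fix an irreducible $G$-module $V_\alpha$ over $\Kb$ whose highest weight $\omega_\alpha$ is a positive multiple of the corresponding fundamental weight. Fix a basis of $V_\alpha$ over $\Kb$ and extend scalars to $\Omega$. Given an absolute value, we use the sup norm in this basis and the associated operator norm. We record three facts.

First, a flag $B$ stabilizes a unique line $v_\alpha(B)\subset V_\alpha$ and a unique line $\varphi_\alpha(B)\subset V_\alpha^*$. The lines $\varphi_\alpha(B')$ and $v_\alpha(B)$ pair nontrivially when $B$ and $B'$ are opposite. The map $B\mapsto(v_\alpha(B))_\alpha$ is an injective morphism from the projective variety $\Fl$ to $\prod_\alpha\mathbb P(V_\alpha)$. Hence $Z$ is cut out in $\Fl^3$ by multihomogeneous polynomials in these lines, with coefficients in $\Kb$.

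Second, a loxodromic $h$ has a simple eigenvalue $\mu$ of largest absolute value on $V_\alpha$. The operators $h^m/\mu^m$ converge to a projector $v\varphi$, with $v\in v_\alpha(h^+)$, $\varphi\in\varphi_\alpha(h^-)$ and $\varphi(v)=1$.

Third, for any $h\in G(\Omega)$, let $R_\alpha(h)=\lim_m\frac1m\log\|h^m\|$ be the logarithm of its spectral radius on $V_\alpha$. Put the semisimple part $h_s$ in a maximal torus, order the roots so that the positive ones satisfy $|\alpha(h_s)|\geqslant1$, and set $\ell_\alpha(h)=\log|\alpha(h_s)|$. Then $R_\alpha(h)=\log|\omega_\alpha(h_s)|$, so the $\ell_\alpha(h)$ are fixed linear combinations of the $R_\beta(h)$. If they are all positive, then $Z_G(h_s)^\circ$ is a torus. This torus contains $h$, so $h$ is loxodromic.

\begin{lemma}\label{lem:product}
\begin{enumerate}
\item[(i)] For $1\leqslant i\leqslant n$, let $A_i=v_i\varphi_i+E_i$ be an operator on $V_\alpha$. Suppose that $\|v_i\|,\|\varphi_i\|\leqslant C$, that $|\varphi_i(v_{i+1})|\geqslant1/C$ for $i<n$, and that $\|E_i\|\leqslant\eta$, where $C\geqslant1$ and $C^4\eta\leqslant1$. Then
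\[
A_1\cdots A_n=\kappa\,(v_1\varphi_n+E),\qquad \kappa=\prod_{i<n}\varphi_i(v_{i+1}),\qquad \|E\|\leqslant C^6\eta .
\]
\item[(ii)] Let $h$ be loxodromic, let $v\in V_\alpha$ be nonzero, and let $0<\varepsilon<1$. Suppose that, for all large $m$, the operator $h^m$ is a scalar multiple of $v\psi_m+E_m$, with $\psi_m\neq0$ and $\|E_m\|\leqslant\varepsilon\|v\|\|\psi_m\|$. Then the line $v_\alpha(h^+)$ contains a vector $v'$ with $\|v'-v\|\leqslant\varepsilon\|v\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Expand the product. A term with $j\geqslant1$ factors $E_i$ has at most $j+1$ blocks of consecutive rank one factors, and it misses at most $2j$ of the scalars $\varphi_i(v_{i+1})$. Its norm is therefore at most
\[
|\kappa|\,C^{2(j+1)}C^{2j}\eta^j\leqslant|\kappa|\,C^6\eta .
\]
The ultrametric inequality gives the result.

(ii) For large $m$, the operator $h^m$ is within $\varepsilon\|h^m\|$ of an operator with image $v_\alpha(h^+)$. Since $\|v\psi_m+E_m\|=\|v\|\|\psi_m\|$, there is an operator $\Pi$ with this image such that $\|\Pi-v\psi_m\|\leqslant\varepsilon\|v\|\|\psi_m\|$. Choose a basis vector $u$ with $|\psi_m(u)|=\|\psi_m\|$, and take $v'=\Pi u/\psi_m(u)$.
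\end{proof}

Call a loxodromic element $h$ \emph{standard} if there is a constant $\tau>0$ such that $\ell_\alpha(h)=\tau\,(k+i)$ for every $i$ and every simple root $\alpha$ of $G_i$. A standard element is separated. It also satisfies $R_\alpha(h^{-1})=R_\alpha(h)$, because the opposition involution preserves each simple factor.

\begin{lemma}\label{lem:torus}
Let $K'$ be a subfield of $\Omega$ over which $G$ is defined. Let $T$ be a maximal $K'$-torus of $G$, split by a finite Galois extension $L/K'$ with group $\Delta$. Suppose that some $z\in L$ satisfies $|z|>1$, and $|\sigma z|=1$ for all $\sigma\in\Delta\setminus\{1\}$. Then for every flag $B\supset T$ there is a standard element $h\in T(K')$ with $h^+=B$.
\end{lemma}

\begin{proof}
Choose $\lambda\in X_*(T)$ and $m>0$ such that $\langle\alpha,\lambda\rangle=m(k+i)$ for each $i$ and each simple root $\alpha$ of $B$ in $G_i$. The element
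\[
h=\prod_{\sigma\in\Delta}\sigma(\lambda(z))=\prod_{\sigma\in\Delta}(\sigma\lambda)(\sigma z)
\]
lies in $T(K')$, and $|\alpha(h)|=|z|^{\langle\alpha,\lambda\rangle}$ for every root $\alpha$.
\end{proof}

Let $F$ be a free group of rank two and $\partial F$ the space of ends of its Cayley tree. The \emph{attracting point} of a nontrivial $w\in F$ is $\lim_m w^m\in\partial F$. Its first letter is the first letter of $w$. We shall use the following remark for both free groups and surface groups. In these groups, centralizers of nontrivial elements are cyclic and malnormal, so that:
\begin{equation}\label{eq:three}
\text{if $[h,u]\neq1$, then $h_1=h$, $h_2=uhu^{-1}$, $h_3=h_2hh_2^{-1}$ pairwise do not commute.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
We first find an absolute value for which $G(K)$ contains a standard element. Let $K'\subset K$ be an infinite finitely generated subfield over which $G$ is defined; it exists by the hypothesis on $K$. Take a maximal $K'$-torus of $G$ and a finite Galois splitting field $L$. The field $K'$ is a finite separable extension of the fraction field $K_1$ of a ring $D$, where $D=\Z$ or $D=E[t]$ for some field $E$.

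The Galois closure $L_1$ of $L$ over $K_1$ is generated by a root of a monic irreducible polynomial $P\in D[X]$. By Euclid's argument, infinitely many primes of $D$ divide some value of $P$. Choose one that does not divide the discriminant. By Hensel's lemma it splits completely in $L_1$. So $L$ has a non-archimedean absolute value whose conjugates under $\mathrm{Gal}(L/K')$ are pairwise inequivalent, and we extend it to $\Omega$. Weak approximation provides an element $z$ as in Lemma~\ref{lem:torus}, and hence a standard element $a\in G(K)$.

Next we escape from $Z$. Some triple lies outside $Z$, and its first two flags are opposite. Since $G$ is transitive on opposite pairs, the flags $B$ with $(a^+,a^-,B)\notin Z$ form a nonempty Zariski-open set. The group $G(K)$ is Zariski-dense in $G$ \cite[18.3]{Borel}. So there is $f\in G(K)$ such that this open set contains all four flags $f^{\pm1}a^{\pm}$. Put $b=faf^{-1}$. By the invariance of $Z$,
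\begin{equation}\label{eq:four}
\text{no triple of distinct flags among $a^+,a^-,b^+,b^-$ lies in $Z$.}
\end{equation}
In particular these four flags are pairwise opposite.

Let $F$ be the abstract free group on the letters $a,b$. For $n\geqslant1$, let $\rho\colon F\to G(K)$ send the letters to $a^n$ and $b^n$. Fix a simple root $\alpha$. For $s\in\{a^{\pm1},b^{\pm1}\}$ we have, on $V_\alpha$,
\[
s^n=\mu_s^n\,(v_s\varphi_s+E_{s,n}),\qquad \log|\mu_s|=R_\alpha(a),\qquad E_{s,n}\to0\ \text{ as } n\to\infty,
\]
with $v_s\in v_\alpha(s^+)$ and $\varphi_s\in\varphi_\alpha(s^-)$. If $s'\neq s^{-1}$, then $s^-$ and $(s')^+$ are opposite, so $\varphi_s(v_{s'})\neq0$. Thus Lemma~\ref{lem:product}(i) applies for large $n$, with a constant $C$ independent of $n$. For every nonempty reduced word $w=s_1\cdots s_l$ it gives
\begin{equation}\label{eq:word}
\rho(w)=\kappa_w\,(v_{s_1}\varphi_{s_l}+E_w),\qquad
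\|E_w\|\leqslant\varepsilon_n\|v_{s_1}\|\|\varphi_{s_l}\|,
\end{equation}
where $\log|\kappa_w|=l\,(nR_\alpha(a)+O(1))$. Here $\varepsilon_n\to0$ independently of $w$, and the implied constant depends on neither $w$ nor $n$.

Let $w$ be cyclically reduced of length $l\geqslant 1$, and apply \eqref{eq:word} to its powers. We get $R_\alpha(\rho(w))=l\,(nR_\alpha(a)+O(1))$ for every $\alpha$, and therefore
\[
\ell_\alpha(\rho(w))=l\,(n\,\ell_\alpha(a)+O(1)).
\]
So for large $n$ the image of every nontrivial element of $F$ is loxodromic and separated. In particular $\rho$ is injective.

If a nontrivial reduced word $w$ begins with $s$, then so do its positive powers. By \eqref{eq:word} and Lemma~\ref{lem:product}(ii), the line $v_\alpha(\rho(w)^+)$ contains a vector within $\varepsilon_n\|v_s\|$ of $v_s$. The complement of $Z$ is open in the topology given by the absolute value on these lines. So, by \eqref{eq:four}, we can fix $n$ so large that $(\rho(w_1)^+,\rho(w_2)^+,\rho(w_3)^+)\notin Z$ whenever $w_1,w_2,w_3$ begin with three different letters.

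We now identify $F$ with its image. Three distinct points of $\partial F$ span a tripod. After translating its center to the identity, they begin with three different letters. Since $Z$ is $G$-invariant, we conclude:
\begin{equation}\label{eq:star}
\text{if $w_1,w_2,w_3\in F\setminus\{1\}$ have distinct attracting points, then $(w_1^+,w_2^+,w_3^+)\notin Z$.}
\end{equation}

Finally, let $H\subset F$ be nonabelian. By \eqref{eq:three} it contains three elements $h_1,h_2,h_3$ that pairwise do not commute. The six elements $h_j^{\pm1}$ have distinct attracting points. By \eqref{eq:star} and Theorem~\ref{thm:flags}, $H$ is Zariski-dense in $G$.
\end{proof}

After its first two paragraphs, this proof used only that $G(K)$ is Zariski-dense and contains a standard element. Both properties hold for $\SL_n(\F_p[t])$ with the absolute value given by the degree: take the image of $\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$ under $\mathrm{Sym}^{n-1}$. This proves the assertion made after Theorem~\ref{thm:free}.

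\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Every $\pi_1(\Sigma_g)$ with $g\geqslant2$ embeds in $\Gamma=\pi_1(\Sigma_2)$, so it suffices to treat $\Gamma$. Let $F\subset G(K)$ be the group just constructed, and let $c$ be the commutator of its two generators. Then $\Gamma=F*_{\langle c\rangle}F'$, where $F'$ is a second copy of $F$.

The torus $T=Z_G(c)^\circ$ is a maximal $K$-torus. Let $B_+=c^+$ and $B_-=c^-$ be the flags of $c$ for the absolute value used above. They contain $T$, so they are defined over $\Kb$. The stabilizer in $F$ of either fixed point of $c$ in $\partial F$ is $\langle c\rangle$. Hence \eqref{eq:star} shows, for either fixed choice of sign, that
\begin{equation}\label{eq:cosets}
\text{$(f_1B_\pm,f_2B_\pm,f_3B_\pm)\notin Z$ if the cosets $f_j\langle c\rangle$ in $F$ are distinct.}
\end{equation}
In particular $fB_\pm$ is opposite to $B_\pm$ when $f\in F\setminus\langle c\rangle$. These are algebraic statements, and we now discard the first absolute value.

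Let $L=K(\theta)$ be a finite Galois extension that splits $T$. Give $\Kb(x)$ the absolute value which is trivial on $\Kb$ and has $|x-\theta|<1$, and extend it to $\Omega$. Apply Lemma~\ref{lem:torus} to $L(x)/K(x)$ with $z=(x-\theta)^{-1}$. We obtain a standard element $y\in T(K(x))$ with $y^\pm=B_\pm$. Since $y$ commutes with $c$, there is a homomorphism $\rho\colon\Gamma\to G(K(x))$ which is the inclusion on $F$, and the inclusion conjugated by $y$ on $F'$.

Let $\mathcal T$ be the Bass--Serre tree of the amalgam \cite{Serre}. Let $e$ be the edge joining the vertex $o$ fixed by $F$ to the vertex $o'$ fixed by $F'$. For a flag $B_0$ defined over $\Kb$, say that a flag $B$ \emph{reduces to} $B_0$ if each line $v_\alpha(B)$ contains a vector at distance less than $1$ from a nonzero $\Kb$-vector of $v_\alpha(B_0)$.

\medskip
\noindent\emph{Claim. Let $\gamma\in\Gamma$ be hyperbolic on $\mathcal T$. Then $\rho(\gamma)$ is loxodromic and separated. If the ray from $o$ to the attracting end of $\gamma$ begins with the edge $fe$, where $f\in F$, then $\rho(\gamma)^+$ reduces to $fB_+$.}
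\medskip

Let $m\geqslant1$ and put $d(o,\gamma^mo)=2l$. The normal form of $\gamma^m$ gives
\[
\rho(\gamma^m)=f_0\,y\,f_1\,y^{-1}f_2\,y\cdots y\,f_{2l-1}\,y^{-1}f_{2l},
\]
with all $f_j\in F$, with $f_0\in f\langle c\rangle$, and with $f_j\notin\langle c\rangle$ for $0<j<2l$.

The weight spaces of $T$ are defined over $\Kb$. So on $V_\alpha$ we have
\[
y^{\pm1}=\mu_\pm\,(v_\pm\varphi_\pm+E_\pm),\qquad \log|\mu_\pm|=R_\alpha(y),\qquad \|E_\pm\|<1,
\]
where $v_\pm\in v_\alpha(B_\pm)$ and $\varphi_\pm\in\varphi_\alpha(B_\mp)$ are nonzero and defined over $\Kb$. For $0<j<2l$, the flag $f_jB_\mp$ is opposite to $B_\mp$. Hence $\varphi_\pm(f_jv_\mp)$ is a nonzero element of $\Kb$, and has absolute value $1$. Lemma~\ref{lem:product}(i) therefore applies with $C=1$, and yields
\[
\rho(\gamma^m)=\kappa_m\,\big((fv_+)\psi_m+E_m\big),\qquad \|\psi_m\|=1,\qquad \|E_m\|\leqslant\max\|E_\pm\|<1,
\]
with $\log|\kappa_m|=d(o,\gamma^mo)\,R_\alpha(y)$. Letting $m\to\infty$, we find that $R_\alpha(\rho(\gamma))$ is $R_\alpha(y)$ times the translation length of $\gamma$, for every $\alpha$. So $\rho(\gamma)$ is loxodromic and standard, hence separated. Lemma~\ref{lem:product}(ii) gives the statement about $\rho(\gamma)^+$, and the Claim is proved.

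Conjugating $\rho$ by $y^{-1}$ exchanges the roles of $F$ and $F'$ and replaces $y$ by $y^{-1}$. For this conjugate, the Claim holds at $o'$, with $B_-$ in place of $B_+$.

Now let $\gamma_1,\gamma_2,\gamma_3$ be hyperbolic elements with distinct attracting ends. We show that
\begin{equation}\label{eq:good}
\big(\rho(\gamma_1)^+,\rho(\gamma_2)^+,\rho(\gamma_3)^+\big)\notin Z.
\end{equation}
After conjugating in $\Gamma$, the center of the tripod spanned by the three ends is $o$ or $o'$. By the symmetry just noted, we may suppose it is $o$. The three rays leave $o$ along distinct edges $f_je$, so the three flags reduce to the flags $f_jB_+$. By \eqref{eq:cosets}, some polynomial over $\Kb$ vanishes on $Z$ but not at $(f_1B_+,f_2B_+,f_3B_+)$. Evaluated on $\Kb$-vectors representing this triple, it has absolute value $1$. It keeps absolute value $1$ when the vectors are moved by less than $1$. This proves \eqref{eq:good}.

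Let $H\subset\Gamma$ be generated by two elements that do not commute. If $H$ fixes a vertex of $\mathcal T$, then $\rho(H)$ is conjugate in $G(K(x))$ to a nonabelian subgroup of $F$, and so is Zariski-dense.

Otherwise $H$ contains a hyperbolic element \cite[I.6.5]{Serre}. Its centralizer is cyclic, so it is not central in $H$. By \eqref{eq:three}, $H$ then contains three hyperbolic elements that pairwise do not commute. As $\langle c\rangle$ is malnormal in $F$, a segment of length two in $\mathcal T$ has trivial pointwise stabilizer. If two hyperbolic elements fix a common end, their commutator fixes a ray, so they commute. Thus our three elements have six distinct ends. By the Claim, \eqref{eq:good} and Theorem~\ref{thm:flags}, the group $\rho(H)$ is Zariski-dense.

It remains to see that $\rho$ is injective. A nontrivial $\gamma\in\Gamma$ fails to commute with some $\delta\in\Gamma$. The group $\rho(\langle\gamma,\delta\rangle)$ is then Zariski-dense in $G$, so it is not cyclic, and $\rho(\gamma)\neq1$.
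\end{proof}

\end{document}
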